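\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\Om}{\Omega}
\newcommand{\cS}{\mathcal S}
\newcommand{\bP}{\mathbf P}
\newcommand{\bT}{\mathbf T}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{The arithmetic of measurable equidecompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
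We determine which implications between equidecomposability relations hold for all group actions when the pieces have to be measurable: they are exactly those that hold in two explicit countable semigroups. In particular, a set can be subtracted from both sides of a measurable equidecomposition whenever each of the two remainders covers it. Also, every law that is valid for arbitrary pieces becomes valid for measurable pieces once its conclusion is multiplied by a suitable positive integer. We solve the same problem for pieces with the property of Baire, where this integer can always be taken to be~$2$.
\end{abstract}

\section{Introduction}

This paper finds all rules of calculation for equidecompositions with measurable pieces. The general statement needs some notation, so we start with the rule on which the proof rests.

\subsection{Subtracting a set}

The following is our setting, except where we discuss the property of Baire.

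\begin{assumption}\label{as:1}
A group $\Ga$ acts by Borel automorphisms on a standard Borel space $\Om$, and it maps the null sets of a $\sigma$-finite Borel measure $\mu$ to null sets.
\end{assumption}

A set is \emph{measurable} if it belongs to the completion of the Borel $\sigma$-algebra. Sets $A,B\subseteq\Om$ are \emph{measurably equidecomposable} if there are a partition $A=A_1\sqcup\dots\sqcup A_k$ into measurable sets and $\ga_1,\dots,\ga_k\in\Ga$ with $B=\ga_1.A_1\sqcup\dots\sqcup\ga_k.A_k$. We say that $A$ \emph{covers} $C$ if $C$ lies in the union of finitely many translates of~$A$.

A classical way to show that two figures have the same content is to add the same figure to both and then to dissect the results. For polytopes, the added figure can always be removed again; see Zylev~\cite{Zy}. His proof uses a finite volume and the fact that every polytope contains a copy of every sufficiently small one. Neither is available under Assumption~\ref{as:1}, but the conclusion survives.

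\begin{theorem}\label{th:sub}
Let $A,B,C\subseteq\Om$ be measurable, with $C$ disjoint from $A\cup B$. Suppose that each of $A$ and $B$ covers $C$. If $A\cup C$ and $B\cup C$ are measurably equidecomposable, then so are $A$ and~$B$.
\end{theorem}

This turns measurable equidecomposability into a linear problem over $\Z$. For a function $\varphi$ on $\Om$, write $(\ga.\varphi)(x):=\varphi(\ga^{-1}.x)$.

\begin{corollary}\label{cr:flow}
Measurable sets $A,B\subseteq\Om$ are measurably equidecomposable if and only if there are a finite set $R\subseteq\Ga$ and bounded measurable functions $\varphi_\ga\colon\Om\to\Z$, $\ga\in R$, whose supports are covered by each of $A$ and $B$, such that
\[
\one_A-\one_B=\sum_{\ga\in R}(\varphi_\ga-\ga.\varphi_\ga).
\]
\end{corollary}

The passage from a bounded integer flow to an equidecomposition is the last step in the Borel circle squaring of Marks and Unger~\cite{MU17}. There it is done for actions of $\Z^d$, by tiling the orbits with sets of small boundary. Corollary~\ref{cr:flow} shows that, for measurable pieces, this step needs no assumption on the group.

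\subsection{The laws of measurable equidecomposability}\label{se:laws}

Let $\N:=\{0,1,\dots\}$, and let $\Ga^*:=\Ga\times\operatorname{Sym}(\N)$ act on $\Om^*:=\Om\times\N$. A subset of $\Om^*$ is \emph{bounded} if its projection to $\N$ is finite. The \emph{type} $[A]$ of a bounded measurable set $A$ is its class under measurable equidecomposability. With addition given by disjoint union, the types form a commutative semigroup $\cS$ with zero. This is the measurable version of Tarski's type semigroup; see \cite[Chapter~10]{TW}. In every semigroup that we consider, $x\le y$ means that $x+z=y$ for some~$z$.

\begin{definition}
A \emph{law} is a statement of the form
\begin{equation}\label{eq:law}
\text{for all }x_1,\dots,x_r,\quad\text{if }\ p_1\le q_1,\ \dots,\ p_s\le q_s,\ \text{ then }\ p\le q,
\end{equation}
where $p_i,q_i,p,q$ are linear forms in $x_1,\dots,x_r$ with coefficients in~$\N$.
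\end{definition}

The order on $\cS$ is antisymmetric, so an equation can be treated as a pair of inequalities.

The best known example is the \emph{cancellation law}: if $nx\le ny$, where $n\ge1$, then $x\le y$. It holds for arbitrary pieces by K\H onig's matching theorem \cite[Theorem~10.20]{TW}, and much of the classical theory is derived from it. All laws that hold for arbitrary pieces were determined by Wehrung~\cite{We}.

When the pieces are restricted, the cancellation law can fail, as was shown by Truss~\cite{Tr} and by Gardner and Laczkovich~\cite{GL}. For measurable pieces, the obstacle is that an $n$-regular bipartite graph need not have a measurable perfect matching. This was discovered by Laczkovich~\cite{La} for $n=2$ and by Kun~\cite{Ku} for all $n$. On the other hand, measurable matchings do exist in the presence of expansion, by the method of Lyons and Nazarov~\cite{LN}. The closest recent work is that of Bernshteyn, Bowen and Weilacher~\cite{BBW}, who study measurable matchings in unbalanced graphs and apply them to type semigroups.

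These results decide individual laws. To our knowledge, the counterpart of Wehrung's theorem, namely a description of all laws that survive, has not been known. It involves the following two semigroups.

\begin{definition}\label{de:PT}
Both $\bP$ and $\bT$ have a zero $0$ and an absorbing element $\infty$. Their other elements are as follows, where $t$ ranges over the positive integers.
\begin{enumerate}[(i),nosep]
\item In $\bP$, they are the pairs $(t,\theta)$ with \emph{angle} $\theta\in\Q/\Z$. They are added coordinatewise.
\item In $\bT$, they are the symbols $t$ and $t^*$. They are added as integers, and a sum is starred if at least one summand is.
\end{enumerate}
We let $\bP_n$ consist of $0$, $\infty$ and the pairs with $n\theta=0$.
\end{definition}

Each element $x$ has a \emph{size} $|x|\in\N\cup\{\infty\}$, obtained by forgetting the angle or the star. In $\bP$, we have $x\le y$ if and only if $x=y$ or $|x|<|y|$. The same holds in $\bT$, except that a starred element is never below a finite unstarred one. The semigroup $\bT$ is an integer version of the one used in~\cite{We}.

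\begin{theorem}\label{th:main}
For every law, the following are equivalent.
\begin{enumerate}[(i),nosep]
\item\label{it:1} It holds in $\cS$ for every action satisfying Assumption~\ref{as:1}.
\item\label{it:2} It holds in $\cS$ for every such action in which $\Ga$ is finitely generated and preserves~$\mu$.
\item\label{it:3} It holds in $\bP$ and in $\bT$.
\end{enumerate}
\end{theorem}

For example, neither $2x=2y$ nor $3x=3y$ implies $x=y$, but the two equations together do. More generally, division is the only thing that is lost when we insist on measurability.

\begin{corollary}\label{cr:transfer}
If the law \eqref{eq:law} holds in all actions for arbitrary pieces, then there is $n\ge1$ such that its hypotheses imply $np\le nq$ in $\cS$, for every action satisfying Assumption~\ref{as:1}. Moreover, there is an algorithm which decides whether a given law satisfies the conditions of Theorem~\ref{th:main}.
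\end{corollary}

\begin{remarks}
\begin{enumerate}[(i),nosep,wide]
\item Among the valid laws is \emph{almost unperforation}: $(k+1)x\le ky$ implies $x\le y$. This law and its stable form (Proposition~\ref{pr:au}) are statements about matchings in unbalanced graphs, as in \cite{LN,BBW}, and we claim no novelty for them. We include a short derivation.
\item Theorem~\ref{th:main} also holds for equidecompositions modulo null sets. Indeed, finitely many of these become exact on a conull Borel set that is invariant under the group elements involved, while the obstructions in Section~\ref{se:examples} ignore null sets.
\end{enumerate}
\end{remarks}

\subsection{Pieces with the property of Baire}

Suppose instead that $\Om$ is a Polish space and that $\Ga$ acts by Borel automorphisms which map meagre sets to meagre sets. Sets and pieces with the property of Baire give the \emph{Baire type semigroup}. It obeys strictly more laws than the measurable one.

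\begin{theorem}\label{th:Baire}
A law holds in the Baire type semigroup of every such action if and only if it holds in $\bP_2$ and in~$\bT$.
\end{theorem}

Thus one can always divide by odd numbers, and the first part of Corollary~\ref{cr:transfer} holds here with $n=2$.

\subsection{Organisation of the paper}

Section~\ref{se:aux} sets up notation and proves a selection lemma. Theorem~\ref{th:sub} and Corollary~\ref{cr:flow} are proved in Section~\ref{se:sub}, and the stable form of almost unperforation in Section~\ref{se:au}. Section~\ref{se:main} contains the proofs of Theorem~\ref{th:main} and Corollary~\ref{cr:transfer}. Theorem~\ref{th:Baire} is proved in Section~\ref{se:Baire}. We finish with some questions.

\section{Notation and auxiliary results}\label{se:aux}

For an integer $m\ge 1$, put $[m]:=\{1,\dots,m\}$. A map $f\colon U\to\Om^*$, where $U\subseteq\Om^*$, is a \emph{piecewise translation} if $U$ has a finite measurable partition such that $f$ agrees with an element of $\Ga^*$ on each part. If countably many parts are allowed, we call $f$ a \emph{$\sigma$-translation}. Images and preimages of measurable sets under such maps are measurable.

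We have $[A]\le[B]$ if and only if there is an injective piecewise translation $A\to B$. The usual proof of the Banach--Schr\"oder--Bernstein theorem \cite[Theorem~3.6]{TW} uses only countable set operations, so $\le$ is antisymmetric on $\cS$. By taking preimages, we also see that
\begin{equation}\label{eq:Riesz}
\text{if }x\le y+z,\text{ then }x=y'+z'\text{ for some }y'\le y\text{ and }z'\le z.
\end{equation}

Let $A,B,C\subseteq\Om^*$ be pairwise disjoint bounded measurable sets, and let $f\colon A\cup C\to B\cup C$ be an injective piecewise translation. The \emph{chains} of $f$ are the components of the directed graph on $A\cup B\cup C$ with edges $x\to f(x)$. Each chain is a cycle or a finite or infinite path. A point of $A$ can only be the first point of its chain, and a point of $B$ only the last. A chain starting in $A$ is infinite or ends in $B$. The union of the chains meeting a measurable set is measurable.

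Let $W$ be a measurable union of chains. Suppose that $f$ is bijective or that all chains in $W$ start in $A$. Using $f$ on $W$ and the identity on $C\setminus W$, we get
\begin{equation}\label{eq:chains}
[A\cap W]+[C]=[B\cap W]+[C].
\end{equation}

Our tool for making measurable choices is the following version of the Lov\'asz Local Lemma. A \emph{constraint} on a set $X$ consists of a finite subset of $X$, its \emph{domain}, and a set of forbidden colourings of the domain with colours from~$[m]$.

\begin{theorem}[Bernshteyn {\cite[Theorem~2.20]{Be}}]\label{th:LLL}
Consider a Borel family of constraints on a standard Borel space $X$, with domains of bounded size. Suppose that a uniformly random colouring violates each constraint with probability at most $p$, that each domain meets the domains of at most $d$ other constraints, and that $p(d+1)^8\le2^{-15}$. Then, for every Borel probability measure (resp.\ compatible Polish topology) on $X$, some measurable (resp.\ Baire measurable) colouring $X\to[m]$ satisfies all constraints.\qed
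\end{theorem}

\begin{lemma}\label{lm:select}
For every $m\ge1$ there is $L=L(m)$ with the following property. Let $f_1,\dots,f_L\colon U\to\Om^*$ be $\sigma$-translations such that the map $(u,i)\mapsto f_i(u)$ is at most $m$-to-one. Then there is a measurable function $i\colon U\to[L]$ for which $u\mapsto f_{i(u)}(u)$ is injective.
\end{lemma}

\begin{proof}
Assume that $m\ge2$, and take $L\ge m$ with
\[
(1-1/m)^{L/m}(Lm+1)^8\le2^{-15}.
\]
The group elements used by $f_1,\dots,f_L$ generate a countable group. Take a Borel null set $N\subseteq\Om^*$, invariant under this group, outside which all pieces of these maps are Borel. As in \cite[Proposition~3.4]{GMP}, we can treat $N$ and its complement separately, and any choice made on $N$ is measurable. On $N$ the choice exists by Hall's theorem, since any $k$ points of $U$ have at least $Lk/m\ge k$ images.

So assume that all data are Borel. Fix a Borel linear order on $U\times[L]$, and let $\rho(u,i)\in[m]$ be the rank of $(u,i)$ among the pairs with the same image. For each $u\in U$, require of a colouring $\chi\colon\Om^*\to[m]$ that $\chi(f_i(u))=\rho(u,i)$ for some $i$. The domain of this constraint has between $L/m$ and $L$ points. Hence we can take $p=(1-1/m)^{L/m}$ and $d=Lm$ in Theorem~\ref{th:LLL}, which we apply to a probability measure having the required null sets. Given the resulting $\chi$, let $i(u)$ be the least suitable $i$. A pair is determined by its image and its rank, so the map $u\mapsto f_{i(u)}(u)$ is injective.
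\end{proof}

\section{Proof of Theorem~\ref{th:sub}}\label{se:sub}

If $A$ covers $C$, then $[C]\le m[A]$ for some $m$. So Theorem~\ref{th:sub} is a special case of the next result. In the language of~\cite{AGOP}, it states that $\cS$ is \emph{separative}.

\begin{theorem}\label{th:sep}
Let $a,b,c\in\cS$ and $m\ge1$. If $a+c=b+c$, $c\le ma$ and $c\le mb$, then $a=b$.
\end{theorem}

Informally, a chain carries a point of $A$ to $B$, but it may be too long to be traversed with boundedly many group elements. We first thin out the chains, so that the set of intermediate points becomes much smaller than $A$ and $B$. Then we exchange $A$ for $B$ in stages, as Zylev~\cite{Zy} does. The selection lemma splits the chains into two classes so that, while one class is being traversed, the endpoints of the other can serve as the intermediate points.

\begin{proof}
Take pairwise disjoint sets $A,B,C$ of types $a,b,c$ and a bijective piecewise translation $f\colon A\cup C\to B\cup C$. By the assumptions, there are piecewise translations $\alpha\colon C\to A$ and $\beta\colon C\to B$ which are at most $m$-to-one. Let $L:=L(2m)$.

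Consider only the chains that meet $A\cup B$. Such a chain either starts in $A$, or is infinite backwards and ends in $B$. Counting from its first point in the former case and from its last point in the latter, cut its part in $C$ into consecutive blocks of $L$ points. Fewer than $L$ points are left over on a finite chain, and none on an infinite one. Let $D$ consist of the first points of all blocks. It is measurable, and $D,f(D),\dots,f^{L-1}(D)$ are pairwise disjoint subsets of~$C$.

For $x\in A\cup D$, let $g(x)$ be the next point of $B\cup D$ on the chain of $x$. It is reached within $2L$ steps, so $g\colon A\cup D\to B\cup D$ is a bijective piecewise translation. Its chains are the traces on $A\cup B\cup D$ of the chains under consideration.

For $x\in A\cup B$, let $r(x)$ be the first point of the chain of $x$ if there is one, and let $r(x):=x$ otherwise. Then $r$ is a $\sigma$-translation, and $r(x)=r(y)$ exactly when $x$ and $y$ are on the same chain. Let $U$ consist of two disjoint copies of $D$. For $i\in[L]$, define $f_i$ as $r\circ\alpha\circ f^{i-1}$ on the first copy and as $r\circ\beta\circ f^{i-1}$ on the second. A chain has at most one point in each of $A$ and $B$, so $(u,i)\mapsto f_i(u)$ is at most $2m$-to-one.

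Lemma~\ref{lm:select} gives measurable functions $i,j\colon D\to[L]$ such that all the points
\[
\alpha'(u):=\alpha\big(f^{i(u)-1}(u)\big)\quad\text{and}\quad\beta'(u):=\beta\big(f^{j(u)-1}(u)\big),\qquad u\in D,
\]
lie on different chains. In particular, $\alpha'\colon D\to A$ and $\beta'\colon D\to B$ are injective piecewise translations.

Let $W$ be the union of the chains of $g$ that meet $\alpha'(D)$. It is disjoint from $\beta'(D)$. Put $d:=[D]$ and
\[
a_1:=[A\cap W],\quad b_1:=[B\cap W],\quad a_2:=[A\setminus W],\quad b_2:=[B\setminus W].
\]
Then $d\le a_1$ and $d\le b_2$. Also, $a_k+d=b_k+d$ for $k=1,2$, by \eqref{eq:chains} applied to $g$. Therefore
\[
a=a_1+a_2=a_1+b_2=b_1+b_2=b,
\]
where the second equality uses $d\le a_1$ and the third uses $d\le b_2$.
\end{proof}

Let us record a consequence. For $x,y,z\in\cS$ and $m\ge1$,
\begin{equation}\label{eq:mz}
x+mz\le y+mz\quad\Longrightarrow\quad x+z\le y+z.
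\end{equation}
Indeed, if $x+w+mz=y+mz$, then Theorem~\ref{th:sep} applies to $a=x+w+z$, $b=y+z$ and $c=(m-1)z$.

\begin{proof}[Proof of Corollary~\ref{cr:flow}]
Given an equidecomposition, let $\varphi_\ga$ be the indicator function of the part of $A$ moved by~$\ga$.

For the converse, note that $-(\psi-\ga.\psi)=\ga.\psi-\ga^{-1}.(\ga.\psi)$. By applying this to the negative parts of the functions $\varphi_\ga$, we can assume that they are all non-negative. A bounded measurable $\varphi\colon\Om\to\N$ has the type $[\varphi]:=[\{(x,k):k<\varphi(x)\}]$, which is additive in $\varphi$ and invariant under $\Ga$. Since $\one_A+\sum\ga.\varphi_\ga=\one_B+\sum\varphi_\ga$, we have $[A]+c=[B]+c$ for $c:=\sum[\varphi_\ga]$. By the assumption on the supports, Theorem~\ref{th:sep} applies.
\end{proof}

\section{Stable almost unperforation}\label{se:au}

Write $x\lesssim_z y$ for $x+z\le y+z$. For fixed $z$, this relation is transitive and compatible with addition. It remains true when $z$ is increased.

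\begin{prop}\label{pr:au}
Let $x,y,z\in\cS$ and $k\ge1$. If $(k+1)x\lesssim_z ky$, then $x\lesssim_z y$.
\end{prop}

We need two lemmas. The first is the case of a large imbalance.

\begin{lemma}\label{lm:weak}
If $L=L(m)$ and $Lx\lesssim_z my$, then $x\lesssim_z y$.
\end{lemma}

\begin{proof}
Let $A_0,B_0,C$ have types $x,y,z$. Let $A$ consist of $L$ copies of $A_0$ and $B$ of $m$ copies of $B_0$, with all these sets disjoint. Take an injective piecewise translation $f\colon A\cup C\to B\cup C$.

For $u\in A_0$ and $i\in[L]$, follow the chain starting at the $i$-th copy of $u$. If it ends in a copy of $v\in B_0$, put $f_i(u):=v$. If it is infinite, let $f_i(u)$ be its first point. Lemma~\ref{lm:select} selects one chain for each $u$ so that no two selected chains end in copies of the same point. Their union $W$ satisfies $[A\cap W]=x$ and $[B\cap W]\le y$, and we are done by~\eqref{eq:chains}.
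\end{proof}

\begin{lemma}\label{lm:common}
If $x\lesssim_z ky$, then there are $u\le x$ and $v\le y$ with $u+z=v+z$ and $x\lesssim_z ku$.
\end{lemma}

\begin{proof}
Take an injective piecewise translation $f\colon A\cup C\to B\cup C$, where $[A]=x$, $[C]=z$, and $B$ consists of $k$ copies of a set $B_0$ of type $y$. Let $V$ be the set of points of $B_0$ having a copy which ends a chain starting in $A$, and put $v:=[V]$. Applying \eqref{eq:chains} to all chains starting in $A$, we get $x\lesssim_z kv$.

For each point of $V$, keep only the chain ending in its first such copy. Let $W$ be the union of these chains and $u:=[A\cap W]$. Then \eqref{eq:chains} gives $u+z=v+z$, and hence $kv+z=ku+z$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:au}]
Starting with $(x_0,y_0,z_0):=(x,y,z)$, we construct triples with
\begin{equation}\label{eq:inv}
x_i\le x,\qquad x_i+z_i=x+z,\qquad y_i+z_i=y+z.
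\end{equation}
The hypothesis gives $x+k(x+z)\le k(y+z)$. So \eqref{eq:inv} implies $x+kz_i\le ky_i+kz_i$, and thus by~\eqref{eq:mz}
\begin{equation}\label{eq:ky}
x\lesssim_{z_i}ky_i.
\end{equation}
In particular $x_i\lesssim_{z_i}ky_i$. By Lemma~\ref{lm:common}, we can write $x_i=x_{i+1}+u_i$ and $y_i=y_{i+1}+v_i$, where $u_i+z_i=v_i+z_i$ and $x_i\lesssim_{z_i}ku_i$. With $z_{i+1}:=z_i+u_i$, the new triple satisfies~\eqref{eq:inv}.

Let $L:=L(k^2)$ and $w:=z_L$. For each $i<L$ we have $x_L\le x_i\lesssim_w ku_i$. By summing these relations and using \eqref{eq:ky}, we obtain
\[
Lx_L\ \lesssim_w\ k(u_0+\dots+u_{L-1})\ \le\ kx\ \lesssim_w\ k^2y_L.
\]
Lemma~\ref{lm:weak} gives $x_L+z_L\le y_L+z_L$, which is the required inequality by~\eqref{eq:inv}.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{se:main}

It is clear that \ref{it:1} implies \ref{it:2}. The other two implications are proved in the next two subsections. All homomorphisms are assumed to preserve zero.

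\subsection{Separating types by homomorphisms}

The following argument is purely algebraic. Passing to groups of differences of ideals is a standard device for separative semigroups, going back to Hewitt and Zuckerman~\cite{HZ}; the need for starred elements was found by Wehrung~\cite{We}.

\begin{prop}\label{pr:separate}
Let $F$ be a finitely generated subsemigroup of $\cS$ containing $0$. If $a,b\in F$ and $a\not\le b$ in $\cS$, then there is a homomorphism $\phi$ from $F$ to $\bP$ or to $\bT$ with $\phi(a)\not\le\phi(b)$.
\end{prop}

\begin{proof}
An \emph{ideal} is a non-empty subset of $\cS$ that is closed under sums and closed downwards. A sum belongs to an ideal if and only if all its terms do.

Let $I$ be the ideal of all $x$ with $x\le mb$ for some $m$. Then $F_0:=F\cap I$ is generated by those generators of $F$ that lie in $I$. It is enough to define $\phi$ on $F_0$, as it can then be extended by $\infty$. If $a\notin I$, take $\phi=0$ on $F_0$. So assume that $a\in I$.

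Let $G$ be the group of differences of $I$, and write $\bar x$ for the image of $x\in I$ in $G$. Thus $\bar x=\bar y$ if and only if $x+c=y+c$ for some $c\in I$. Put $\delta:=\bar b-\bar a$ and
\[
K:=\{e\in I:\ \bar e+\bar e'=n\delta\ \text{ for some }e'\in I\text{ and }n\ge1\}.
\]

\medskip\noindent\textbf{Case 1.} Suppose that $K=\emptyset$.

Then $\delta$ is not a non-negative rational combination of the generators of $F_0$ in $G\otimes\Q$. By Farkas' lemma, there is a linear functional $\lambda\colon G\otimes\Q\to\Q$ which is non-negative on these generators and negative on $\delta$. After scaling, it maps $F_0$ to $\N\subseteq\bT$, with $\lambda(a)>\lambda(b)$, as required.

\medskip
From now on $K\ne\emptyset$, so $K$ is an ideal. Let $H:=\{\bar e_1-\bar e_2:e_1,e_2\in K\}$, a subgroup of $G$. Observe that if $e\in I$ and $m\bar e\in H$ for some $m\ge1$, then $e\in K$. Indeed, from $m\bar e=\bar e_1-\bar e_2$ and $\bar e_1+\bar e'=n\delta$ we get $m\bar e+\bar e_2+\bar e'=n\delta$.

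It follows that no non-trivial non-negative combination of the generators of $F_0$ outside $K$ vanishes in $(G/H)\otimes\Q$. By Gordan's lemma, some linear functional on this space takes positive integer values on all these generators. It defines a homomorphism $\lambda\colon F_0\to\N$ which vanishes exactly on $F_0\cap K$. Some positive multiple of $\delta$ is in $H$, so $\lambda(a)=\lambda(b)$.

Let $J$ be the ideal of all $x$ with $x\le ma+e$ for some $m\in\N$ and $e\in K$.

\medskip\noindent\textbf{Case 2.} Suppose that $\delta\notin H$.

Take a homomorphism $\chi\colon G/H\to\Q/\Z$ with $\chi(\delta)\ne0$. Define $\phi\colon F_0\to\bP$ by $\phi(x):=0$ for $x\in K$ and $\phi(x):=(\lambda(x),\chi(\bar x))$ otherwise. The elements $\phi(a)$ and $\phi(b)$ are distinct and have the same size, so they are incomparable.

\medskip\noindent\textbf{Case 3.} Suppose that $b\notin J$.

Define $\phi\colon F_0\to\bT$ by $\phi(x):=\lambda(x)$ for $x\in J$ and $\phi(x):=\lambda(x)^*$ otherwise. This makes sense since $K\subseteq J$, and it is a homomorphism since $J$ is an ideal. We have $\phi(a)=t$ and $\phi(b)=t^*$ for some $t\ge1$, so $\phi(a)\not\le\phi(b)$.

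\medskip\noindent\textbf{Case 4.} Suppose that $\delta\in H$ and $b\in J$.

We show that this is impossible. Take $e_1,e_2,e_3\in K$ and $m$ with $\delta=\bar e_1-\bar e_2$ and $b\le ma+e_3$. Since $e_1+e_2+e_3\in K$, there are $e\in I$ and $n\ge1$ such that $e\ge e_1+e_2+e_3$ and $\bar e=n\delta$. The equations
\[
na+e=nb\qquad\text{and}\qquad a+e_1+e=b+e_2+e
\]
hold in $G$. Each of their four sides has a multiple that is at least $b$. Hence, by Theorem~\ref{th:sep}, they hold in~$\cS$.

The second equation gives $a\le b+2e$. By \eqref{eq:Riesz}, we can write $a=u+a_0$ and $b=u+b_0$ with $a_0\le2e$. By the first equation,
\[
(2n+1)a_0+2nu\ \le\ 2na+2e\ =\ 2nb_0+2nu.
\]
Now \eqref{eq:mz} and Proposition~\ref{pr:au} give $a_0+u\le b_0+u$. That is, $a\le b$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}, \ref{it:3}$\Rightarrow$\ref{it:1}]
Suppose that \eqref{eq:law} fails at $x_1,\dots,x_r\in\cS$. Choose $w_i\in\cS$ with $p_i+w_i=q_i$ for $i\in[s]$. Apply Proposition~\ref{pr:separate} to the semigroup generated by all $x_j$ and $w_i$, with $a$ and $b$ being the values of $p$ and $q$. Then the law fails at $\phi(x_1),\dots,\phi(x_r)$.
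\end{proof}

\subsection{Realising the two semigroups}\label{se:examples}

An \emph{embedding} is a homomorphism $\iota$ such that $\iota(x)\le\iota(y)$ implies $x\le y$. A law that fails in a semigroup fails in every semigroup into which it embeds. Also, a law that fails in $\bP$ fails in some $\bP_n$. So the implication \ref{it:2}$\Rightarrow$\ref{it:3} follows from Lemmas~\ref{lm:T} and~\ref{lm:P} below.

In both lemmas, it is enough to embed the elements of finite size. Indeed, let $\mathbb F_2$ be the free group of rank 2, with the counting measure, and pass to the action of $\Ga\times\mathbb F_2$ on $\Om\times\mathbb F_2$. The map $[A]\mapsto[A\times\{1\}]$ is an embedding. As $\mathbb F_2$ is paradoxical, the type $w$ of the whole new space satisfies $2w=w$. Hence $w$ absorbs every old type. It is not below any of them, so it can serve as $\iota(\infty)$.

\begin{lemma}\label{lm:T}
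The semigroup $\bT$ embeds into $\cS$ for some action of a finitely generated group on a countable set with the counting measure.
\end{lemma}

\begin{proof}
For $j\ge1$, take the binary tree of all $0/1$-words of length at most $j$, and let $\Om$ be the disjoint union of these trees. Colour its edges properly with three colours, and let $\Ga$ be generated by the three corresponding involutions.

Let $N$ be the set of non-leaves, $V$ the set of words containing the letter $1$, and $Y:=V\setminus N$. Send each $x\in N$ to $x1$ and a second copy of each $x\in N\cap V$ to $x0$. This gives a bijection onto $V$, so $[N]+[N\cap V]=[Y]+[N\cap V]$. With $s:=[\Om]$ and $h:=[\Om\setminus N]+[Y]$, we conclude that $s+s=h+s$. Thus $\iota(t):=th$ and $\iota(t^*):=ts$ define a homomorphism.

Suppose that $\iota(x)\le\iota(y)$. Both $h$ and $s$ have $2^{j+1}-1$ points in the $j$-th tree. Hence $|x|\le|y|$, and if $|x|=|y|$ then $\iota(x)=\iota(y)$. Moreover, $s\not\le mh$ for every $m$, because there are roots arbitrarily far from the leaves. These facts together give $x\le y$.
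\end{proof}

This example also shows that one of the two inequalities for $c$ would not suffice in Theorem~\ref{th:sep}.

For $\bP_n$ we need a regular bipartite graph without non-zero bounded measurable circulations. Such graphs are due to Kun~\cite{Ku}. We give a short variant of his inverse limit construction.

\begin{lemma}\label{lm:Kun}
For every $n\ge2$, there are measure-preserving Borel automorphisms $\alpha,\beta$ of a standard probability space $(\Om,\mu)$, each with all orbits of size $n$, that have the following property. If a bounded measurable $h\colon\Om\to\R$ has sum $0$ on almost every orbit of $\alpha$ and of $\beta$, then $h=0$ almost everywhere.
\end{lemma}

\begin{proof}
Let $N_j:=2^{j+1}$, $E_0:=\Z/n\Z$ and $E_{j+1}:=E_j\times[N_j]\times\Z/n\Z$. Let $\Om$ be the inverse limit of these sets, with the uniform measure, and write $x_j\in E_j$ for the projection of $x\in\Om$. Choose $D_j\subseteq E_j$ so that every cylinder set in $\Om$ is the preimage of some $D_j$. Let $\alpha$ add $1$ to the coordinate in~$E_0$.

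For $y=(e,t,i)\in E_{j+1}$, put $t_j(y):=t$ and $s_j(y):=t+\one_{D_j}(e)$. Call $y$ \emph{regular} if $2\le s_j(y)\le N_j$. Define permutations $\beta_j$ of $E_j$ by $\beta_0(e):=e+1$ and
\[
\beta_{j+1}(y):=\begin{cases}\big(\beta_j(e),\ s_j(y)-\one_{D_j}(\beta_j(e)),\ i\big)&\text{if $y$ is regular},\\ (e,\ t,\ i+1)&\text{otherwise}.\end{cases}
\]
Each orbit of $\beta_{j+1}$ has size $n$ and projects into an orbit of $\beta_j$, and $s_j$ is constant on it.

The proportion of irregular points in $E_{j+1}$ is $1/N_j$. By the Borel--Cantelli lemma, the set $\Om_0$ of those $x$ for which $x_j$ is regular for all large $j$ is conull. For $x\in\Om_0$, the points $\beta_j(x_j)$ with $j$ large are compatible, so they define a point $\beta(x)\in\Om_0$. All orbits of $\beta$ on $\Om_0$ have size $n$, and $\beta(x)_j$ is in the $\beta_j$-orbit of $x_j$ for every $j$. Since $\beta(x)_j=\beta_j(x_j)$ with probability tending to 1, the map $\beta$ preserves the measure of each cylinder set. Extend $\beta$ by the identity, and then replace $\Om$ with the largest subset of $\Om_0$ invariant under $\alpha$ and $\beta$. This set is Borel and conull.

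As functions on $\Om$, $t_j$ is $\alpha$-invariant and $s_j$ is $\beta$-invariant. So a function $h$ as in the statement is orthogonal to both, and thus to $s_j-t_j$. Hence its integral over every cylinder set is $0$.
\end{proof}

\begin{lemma}\label{lm:P}
For every $n\ge2$, the semigroup $\bP_n$ embeds into $\cS$ for some measure-preserving action of a finitely generated group.
\end{lemma}

\begin{proof}
Let $\Ga$ be generated by $\alpha$ and $\beta$ from Lemma~\ref{lm:Kun}. Let $A$ and $B$ be Borel transversals for the orbits of $\alpha$ and $\beta$ respectively, with types $a$ and $b$. Then $na=nb=[\Om]$, so
\[
\iota(t,k/n):=(nt-k)a+kb,\qquad t\ge1,\quad 0\le k<n,
\]
defines a homomorphism. The type $\iota(t,k/n)$ has measure~$t$.

Suppose that $\iota(t,k/n)\le\iota(t',k'/n)$. Then $t\le t'$, and we have to show that $t=t'$ implies $k=k'$. If $t=t'$, the two types differ by a null set. Hence $(k'-k)(\one_A-\one_B)$ is almost everywhere a finite sum of functions of the form $\one_Z-\ga.\one_Z$. Write each $\ga$ as a positive word in $\alpha,\beta$ and telescope. This gives bounded measurable $\varphi,\psi\colon\Om\to\Z$ such that, almost everywhere,
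\[
h:=(k'-k)\one_A+\varphi-\alpha.\varphi=(k'-k)\one_B+\psi-\beta.\psi.
\]
The function $h$ has sum $k'-k$ on almost every orbit of $\alpha$ and of $\beta$. By Lemma~\ref{lm:Kun}, $h=(k'-k)/n$ almost everywhere. As $h$ is integer-valued, $k=k'$.
\end{proof}

This completes the proof of Theorem~\ref{th:main}.

\begin{proof}[Proof of Corollary~\ref{cr:transfer}]
In Lemma~\ref{lm:T} all sets are measurable, so the given law holds in $\bT$. By Theorem~\ref{th:main}, it remains to find $n$ such that the hypotheses imply $np\le nq$ in~$\bP$.

Take values in $\bP$ that satisfy the hypotheses. Their sizes satisfy them in $\bT$, so $|p|\le|q|$. Only the case $0<|p|=|q|<\infty$ needs attention. Let $X$ be the set of variables of finite non-zero size, and let $\mathbf t\in\Z^X$ list their sizes. Call $i\in[s]$ \emph{tight} if $|p_i|=|q_i|<\infty$. Let $v_i,v\in\Z^X$ be the coefficient vectors of $q_i-p_i$ and $q-p$ on~$X$.

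We claim that $v$ is in the rational span of the vectors $v_i$ with $i$ tight. Otherwise some $\mathbf w\in\Z^X$ is orthogonal to all of them and has $v\cdot\mathbf w<0$. Then, for a large integer $M$, the sizes $M\mathbf t+\mathbf w$ on $X$ violate the law in $\bT$, a contradiction.

So $nv$ is an integer combination of these vectors for some $n\ge1$. For tight $i$ we have $p_i=q_i$ in $\bP$, so $v_i$ annihilates the vector of angles. Hence $np=nq$. The integer $n$ depends only on $X$ and the set of tight indices. There are finitely many choices for these, and a common multiple works for all of them.

The same case distinction decides any law. Specify which variables are zero, infinite or starred, and how the sizes of the two sides of each inequality compare. The existence of such sizes is a linear programming problem. In $\bP$, when $0<|p|=|q|<\infty$, angles that satisfy the hypotheses and violate the conclusion exist exactly if $v$ is not an integer combination of the vectors $v_i$ with $i$ tight.
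\end{proof}

\section{Proof of Theorem~\ref{th:Baire}}\label{se:Baire}

In this section, $\cS$ is the Baire type semigroup. Sections~\ref{se:aux}--\ref{se:au} and Proposition~\ref{pr:separate} remain valid with meagre sets in place of null sets, by the category part of Theorem~\ref{th:LLL}. The new fact needed is that Case~2 of that proposition requires only angles of order 2. We use the following special case of \cite[Theorem~1.3]{MU16}.

\begin{theorem}[Marks and Unger~\cite{MU16}]\label{th:MU}
Consider a locally finite bipartite Borel graph on a Polish space. If every finite subset $Z$ of either part has at least $2|Z|$ neighbours, then some Borel matching covers all vertices outside a meagre set.\qed
\end{theorem}

The first step of the next proof, rounding along cycles, is also used in \cite{BKS,BW}; for matchings in the resulting forests compare~\cite{CM}.

\begin{lemma}\label{lm:two}
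Consider an $n$-regular bipartite multigraph, $n\ge1$, whose vertices and edges form subsets of $\Om^*$ with the property of Baire, and whose two endpoint maps are piecewise translations. Then there is a bounded Baire measurable integer-valued function $\varphi$ on the edges which has sum $2$ at every vertex.
\end{lemma}

\begin{proof}
The components meeting a meagre set form a meagre set. On them we can use twice the indicator function of any perfect matching. So we may discard meagre sets, and in particular assume that the graph is Borel.

By \cite[Lemma~7.3]{KM}, the cycles (including those of length 2) split into countably many Borel families of edge-disjoint cycles. Give each edge the weight $1/n$ and go through these families in turn. If all weights on a cycle are in $(0,1)$, then alternately increase and decrease them by the same amount, until one becomes an integer. The direction is chosen using a Borel linear order. The sum at each vertex stays 1, and integer weights never change.

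The edges whose weight never becomes an integer form a Borel forest $F$. Each vertex of $F$ has degree at least 2 in $F$, and its other edges have final weight 0. Outside $F$, let $\varphi$ be twice the final weight. On the 2-regular components of $F$, put $\varphi:=1$, and remove these components from~$F$.

A \emph{tail} is an infinite path $v_0,v_1,\dots$ in $F$ where $v_0$ has degree at least 3 and all other vertices have degree 2. In each tail, replace the edges $v_kv_{k+1}$ with $k\ge1$ by the edges $v_kv_{2k}$ and $v_kv_{2k+1}$. It suffices to find $\varphi$ on the new forest $F'$, since its value $c$ on $v_0v_1$ can be continued along the tail as $c,2-c,c,\dots$.

Let $Y$ be the set of vertices of degree at least 3 in $F'$. Then $F'$ is a subdivision of a forest $F''$ on $Y$ of bounded degree and minimum degree at least 3. A finite set $Z\subseteq Y$ meets at least $2|Z|$ edges of $F''$. So at least $2|Z|$ vertices are within distance 1 of $Z$ in $F''$, and at least $4|Z|$ are within distance 2. Apply Theorem~\ref{th:MU} to the graph between $Y\times\{0,1\}$ and $Y$ which joins points at distance at most 2. After discarding a meagre set, we get Borel injections $g_0,g_1\colon Y\to Y$ with disjoint images, which move points by at most 2 in~$F''$.

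The points $g_0^k(g_1(y))$, for $k\in\N$ and $y\in Y$, are all distinct. For each $y$, join the consecutive points of the sequence $y,g_1(y),g_0(g_1(y)),\dots$ by paths in $F'$. The resulting infinite walks together use each edge a bounded number of times. Start with $\varphi=1$ on $F'$. Then, along the walk from each $y$, add alternately $2-\deg(y)$ and $\deg(y)-2$. This corrects the sum at $y$ and changes no other sum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Baire}]
We first show, in the notation of Proposition~\ref{pr:separate}, that every torsion element of $G/H$ has order at most 2. Let $x,y\in I$ and $n(\bar x-\bar y)\in H$. After adding the same element of $I$ to $x$ and $y$, we have $nx+e=ny+e'$ with $e,e'\in K$.

This equidecomposition defines a bipartite multigraph of maximum degree at most $n$ between disjoint sets $A$ and $B$ of types $x$ and $y$. The set of vertices of degree less than $n$ has its type in $K$. Add a mirror copy of the graph, and join each such vertex to its copy by as many edges as are needed to make the graph $n$-regular. Take $\varphi$ from Lemma~\ref{lm:two} and restrict it to the original edges.

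By additivity, a bounded Baire measurable integer-valued function whose support has type in $I$ defines an element of $G$. This element does not change when the function is pushed forward by a piecewise translation. The push-forwards of $\varphi$ to $A$ and to $B$ equal 2 at all vertices of degree $n$. Hence $2(\bar x-\bar y)\in H$, as claimed.

In Case~2, the image of $\delta$ is thus a non-zero torsion element of the subgroup of $G/H$ generated by $F_0$, and this subgroup has the form $\Z^k\oplus(\Z/2\Z)^l$. So we can choose $\chi$ on it with values in $\frac12\Z/\Z$. It follows that every law valid in $\bP_2$ and $\bT$ holds in~$\cS$.

For the converse, Lemma~\ref{lm:T} applies with the discrete topology, and it remains to embed $\bP_2$. We use a form of Laczkovich's example~\cite{La}. Fix an irrational $\tau$, and let $\alpha(x):=-x$ and $\beta(x):=\tau-x$ act on $\R/\Z$, with the orbits of their fixed points removed. Each orbit is a two-way infinite path. Define $\iota$ as in Lemma~\ref{lm:P}, and suppose that $\iota(t,k/2)+w=\iota(t',k'/2)$.

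On any $M$ consecutive points of an orbit, $w$ has $(t'-t)M+O(1)$ points. Hence $t\le t'$. If $t=t'$, then $w$ is finite on each orbit, and so it is meagre because the orbits are dense. Next, a Baire measurable function with sum 0 on the orbits of $\alpha$ and $\beta$ is invariant under the rotation $\beta\alpha$. It is therefore constant on a comeagre set, and the constant is 0. So the end of the proof of Lemma~\ref{lm:P} applies and gives $k=k'$.
\end{proof}

\section{Concluding remarks}

Theorem~\ref{th:main} describes the laws common to all actions. A particular action may satisfy more. For example, it would be interesting to know for which $n$ the semigroup $\bP_n$ embeds into the measurable type semigroup of $\R^3$ with its full isometry group.

Our proofs do not give Borel pieces, since Lemma~\ref{lm:select} makes an arbitrary choice on a null set. Bernshteyn, Bowen and Weilacher \cite[Question~7.7]{BBW} ask whether $(k+1)x\le kx$ implies $2x\le x$ for Borel types. More generally, one can ask for a description of all laws of Borel equidecomposability, and whether they form a decidable set.

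\end{document}
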